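\documentclass{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\title{Realizing the Pontryagin and Rigid Secondary Classes of Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\e}{\mathbf{e}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\begin{document}

\maketitle

\begin{abstract}
\noindent We prove that the real Pontryagin classes of the normal bundles of codimension $q$ foliations satisfy no universal relation in degrees below $2q$. For odd $q$ this shows that Bott's vanishing theorem accounts for all the relations. We also show that rigid secondary classes in $H^*(WO_q)$ can be non-zero: for $q=5$ and every $q\ge 7$ we find linearly independent ones, whose number grows like $2^{q/2}$. Both results come from one family of foliations. It is built from a universal boundary relation in group homology, and its secondary classes reduce to the Karoubi--Hamida forms of the Borel classes.
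\end{abstract}

\section{Introduction}\label{sec:intro}

Let $B\Gamma_q$ be Haefliger's classifying space for smooth foliations of codimension $q$. The characteristic classes defined by connections on the normal bundle form the image of the Bott--Haefliger homomorphism
\[
\Delta\colon H^*(WO_q)\longrightarrow H^*(B\Gamma_q;\R)
\]
of \cite{Bott72,BH}. They are of three kinds: polynomials in the Pontryagin classes, \emph{variable} secondary classes such as the Godbillon--Vey class, and \emph{rigid} secondary classes, which are constant in smooth families of foliations \cite{He73}. The problem of deciding which of them are non-zero on some foliation dates from the early 1970s; see \cite{Hu09} for a survey.

Many variable classes are detected by locally homogeneous foliations and their deformations \cite{Baker,He78,KT}. Much less is known about the other two kinds. Bott \cite{Bott70} proved that the Pontryagin ring vanishes in degrees above $2q$. The Haefliger--Thurston conjecture predicts that it has no other relations, and Thurston's connectivity theorem \cite{Th} confirms this in degrees up to $q+2$. Products of the resulting examples show that every Pontryagin monomial of degree at most $2q$ is non-zero and that certain monomials are independent (see \cite{Mo,Hu24}). However, products cannot detect the Pontryagin character in their top degree, and to our knowledge $q+2$ has remained the range in which all relations are excluded. Non-zero rigid classes were found by Hurder \cite{Hu81,Hu24} for foliations with a framed normal bundle, but those classes depend on the framing. We know of no earlier foliation on which a rigid secondary class from $H^*(WO_q)$ is non-zero.

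We address both questions with a single independence result (Theorem \ref{thm:main}). It implies that
\[
H^k(BO(q);\Q)\longrightarrow H^k(B\Gamma_q;\Q)\quad\text{is injective for all } k<2q,
\]
which determines the kernel completely when $q$ is odd (Corollary \ref{cor:pont}). It also gives non-zero rigid classes for $q=5$ and all $q\geq 7$, the first being $h_3c_2^2\in H^{13}(WO_5)$ (Corollary \ref{cor:rigid}).

Our construction shares two ingredients with the approach to Borel's regulator of Choo, Mannan, S\'anchez-Garc\'ia and Snaith \cite{CMSS}. They form a cycle from commuting diagonal matrices over a ring of Laurent polynomials, bound it once by a universal chain, use that chain to build new cycles, and evaluate the Borel class through the form $\Tr(\nu^{-1}d\nu)^{2i-1}$ of \cite{Ha}. Like them, we bound a product cycle and use this form, here for groups of diffeomorphisms; their series expansion and free derivative will not be needed. The commuting matrices $\operatorname{diag}(t_j,1)$ over $\Z[t_1^{\pm1},\dots,t_n^{\pm1}]$ act on $T^n\times S^2$ and produce Pontryagin classes of degree about $2n$. The group they generate is normalized by $SL_n(\Z)$, so the same $n$ transverse directions also carry Borel classes. The product of the two is a rigid class.

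The proof has three stages. In Section \ref{sec:boundary} we prove a boundary relation which holds for every equivariant Hermitian line bundle, and which yields a further Chern class without increasing the codimension. In Section \ref{sec:construct} we apply it repeatedly to construct the foliations, and in Section \ref{sec:compute} we compute their classes. Appendix \ref{app} describes a closed real analytic example which does not use Section \ref{sec:boundary}.

We do not prove that $\Delta$ is injective. In particular we leave open the independence of the Pontryagin classes in the single degree $2q$ when $q$ is even, and the existence of non-zero rigid classes for $q=3,4,6$. (For $q\le2$ there are no rigid classes.)

\begin{remark}
Section \ref{sec:boundary} uses two standard devices: the `centre kills' argument of scissors congruence theory \cite{Du}, and division by small denominators, as in Herman's work on diffeomorphisms of the torus \cite{Her}.
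\end{remark}

\section{Characteristic classes of foliations}\label{sec:classes}

In this section we recall the homomorphism $\Delta$ (\S\ref{sub:delta}) and the Borel classes (\S\ref{sub:borel}), and then specify the classes that we shall detect (\S\ref{sub:adm}). Unless otherwise stated, cohomology has real coefficients, and the homology and cohomology of a group are those of the discrete group. We write $\e(s)=\exp(2\pi\sqrt{-1}\,s)$.

\subsection{The characteristic homomorphism}\label{sub:delta}

Give the variable $c_j$ weight $j$ and degree $2j$. The differential graded algebra $WO_q$ is
\[
WO_q=\Lambda(h_i : i \text{ odd},\ i\le q)\otimes \R[c_1,\dots,c_q]/(\text{weight}>q),\qquad dh_i=c_i .
\]
For a set $I$ of odd indices and a multiset $J$ of indices we write $h_I$ and $c_J$ for the corresponding products, and $|J|$ for the weight of $c_J$. We put $\min\emptyset=\infty$ and $\max\emptyset=0$. The monomial $h_Ic_J$ is a cocycle if $\min I+|J|>q$. Those cocycles for which, in addition, $|J|\le q$ and every odd entry of $J$ is at least $\min I$ form Vey's basis of $H^*(WO_q)$ \cite{Go}. A basis element with $I\neq\emptyset$ is \emph{rigid} if $\min I+|J|>q+1$.

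Let $E$ be a manifold with a foliation of codimension $q$ and normal bundle $Q$. A \emph{foliated bundle} on $E$ is a vector bundle with a flat partial connection along the leaves, and $Q$ is an example. A connection is \emph{adapted} if it extends the partial connection. Let $F^1$ be the ideal of differential forms which restrict to zero on the leaves, and let $F^k$ be its $k^{\rm th}$ power. The curvature of an adapted connection has entries in $F^1$, and
\begin{equation}\label{eq:bott}
F^{q+1}=0 .
\end{equation}

For a connection $\nabla$ with curvature $\Omega$, define forms $c_j(\nabla)$ by $\sum_j c_j(\nabla)=\det(1+\Omega/2\pi)$. Choose on $Q$ an adapted connection $\nabla^1$ and a connection $\nabla^0$ preserving some metric, and let $\widetilde\nabla=(1-t)\nabla^0+t\nabla^1$ over $E\times[0,1]$. Then
\[
c_j\longmapsto c_j(\nabla^1),\qquad h_i\longmapsto\int_{[0,1]}c_i(\widetilde\nabla)
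\]
defines a map from $WO_q$ to the forms on $E$. The induced map in cohomology is independent of the choices, and it is the composite of $\Delta$ with pull-back along the classifying map $E\to B\Gamma_q$ \cite{Bott72,BH}. It sends $c_{2j}$ to the Pontryagin class $p_j(Q)$.

\subsection{The Borel classes}\label{sub:borel}

Let $V$ be a flat real vector bundle of rank $n$. In a flat frame, a metric on $V$ is a positive definite matrix of functions $\nu$. The \emph{Karoubi--Hamida forms}
\[
\omega_i=\Tr(\nu^{-1}d\nu)^{2i-1}
\]
are closed and independent of the frame. They vanish for even $i$, by transposition, and for $i>n$ (see (\ref{eq:flat}) below). Their cohomology classes are characteristic classes of flat bundles, and so define the \emph{Borel classes} $b_i\in H^{2i-1}(SL_n(\Q))$. Integrating $\omega_i$ over affine simplices of positive definite matrices gives, up to normalization, the cocycle of \cite{Ha,CMSS}.

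Borel and Yang \cite{BY} proved that the algebra of invariant forms on $SL_n(\R)/SO(n)$ maps isomorphically to $H^*(SL_n(\Q))$. That algebra is $H^*(SU(n)/SO(n))$, and it contains the exterior algebra on the $\omega_i$ with $i$ odd and $3\le i\le n$. Writing $b_I=\prod_{i\in I}b_i$, we therefore have the following.

\begin{thm}[Borel--Yang]\label{thm:BY}
The classes $b_I\in H^*(SL_n(\Q))$, where $I$ runs over the sets of odd integers between $3$ and $n$, are linearly independent.
\end{thm}

\subsection{Admissible classes}\label{sub:adm}

\begin{df}
A monomial $h_Ic_J\in WO_q$ is \emph{admissible} if all entries of $J$ are even and
\[
|J|<q,\qquad \min I+|J|>q,\qquad \max I+\max J\le q .
\]
\end{df}

Admissible monomials belong to Vey's basis. The first two inequalities force every element of $I$ to be at least $3$.

\begin{thm}\label{thm:main}
For every $q\ge1$, the images under $\Delta$ of the admissible monomials are linearly independent in $H^*(B\Gamma_q;\R)$.
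\end{thm}

\begin{cor}\label{cor:pont}
The map $H^k(BO(q);\Q)\to H^k(B\Gamma_q;\Q)$ is injective for $k<2q$. If $q$ is odd, the Pontryagin ring of $B\Gamma_q$ is exactly
\[
\Q[p_1,\dots,p_{(q-1)/2}]\,/\,(\textup{degree}>2q).
\]
\end{cor}

\begin{proof}
Every Pontryagin monomial of degree less than $2q$ is admissible, with $I=\emptyset$. For odd $q$ there is none of degree $2q$, and those of higher degree vanish by Bott's theorem.
\end{proof}

\begin{cor}\label{cor:rigid}
The rigid secondary classes span a subspace of $H^*(B\Gamma_q;\R)$ of dimension at least $2^{(q-3)/2}-1$ if $q\ge5$ is odd, and at least $2^{(q-6)/2}-1$ if $q\ge 8$ is even.
\end{cor}

\begin{proof}
For odd $q$ take $h_Ic_2^{(q-1)/2}$ with $\emptyset\ne I\subset\{3,5,\dots,q-2\}$. For even $q$ take $h_Ic_2^{(q-2)/2}$ with $\emptyset\ne I\subset\{5,7,\dots,q-3\}$. All of these are admissible and rigid.
\end{proof}

The next three sections prove Theorem \ref{thm:main}.

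\section{A universal boundary relation}\label{sec:boundary}

Throughout this section a group $G$ acts by diffeomorphisms on a manifold $M$, and $L\to M$ is an equivariant Hermitian line bundle; thus $G$ acts on $L$ by unitary bundle maps. We let larger groups act on the $2$-sphere bundle $M'=\mathbb P(L\oplus\C)$. A vanishing result (\S\ref{sub:schwartz}) shows that a certain product cycle always bounds (\S\ref{sub:product}). This gives an equivariant line bundle on $M'$ whose Chern class detects the cohomology of $G$ (\S\ref{sub:newbundle}).

\subsection{Homology with Schwartz coefficients}\label{sub:schwartz}

Let $\cO=C^\infty(M,\R)$ and let $A$ be the additive group of smooth sections of $L$. It is a projective $\cO$-module of rank $2$, and it acts on the total space of $L$ by fibrewise translations $\tau_\sigma$, $\sigma\in A$. Let $D$ be fibrewise multiplication by $2$, and put
\[
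K(L)=A\rtimes(G\times\langle D\rangle).
\]
Let $\cS(L)$ be the space of smooth real functions on the total space of $L$ which, together with all their derivatives, decrease rapidly along the fibres, locally uniformly over $M$. It is a $K(L)$-module.

\begin{lem}\label{lem:deriv}
For $\sigma\in A$, the fibrewise derivative $\partial_\sigma$ induces the zero map on $H_*(A;\cS(L))$.
\end{lem}

\begin{proof}
We may complexify. The fibrewise Fourier transform turns $\tau_\sigma$ into multiplication by $\e(\phi)$, where $\phi$ is the fibrewise linear function on the real dual of $L$ defined by $\sigma$. It turns $\partial_\sigma$ into multiplication by a constant multiple of $\phi$.

The function $R(s)=|\e(s)-1|^2+|\e(\sqrt2 s)-1|^2$ on $\R$ vanishes only at $0$, and to order exactly $2$. For integers $m,m'$, not both zero, we have $|\sqrt2m-m'|\ge(\sqrt2|m|+|m'|)^{-1}$. Hence there is $c>0$ with $R(s)\ge cs^{-2}$ for $|s|\ge1$. The functions
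\[
u_1(s)=\frac{s\,(\e(-s)-1)}{R(s)},\qquad u_2(s)=\frac{s\,(\e(-\sqrt2s)-1)}{R(s)}
\]
are therefore smooth, and all their derivatives have polynomial growth. So multiplication by $u_1(\phi)$ or $u_2(\phi)$ preserves the Schwartz space. From the identity
\[
s=u_1(s)(\e(s)-1)+u_2(s)(\e(\sqrt2s)-1)
\]
we obtain $\partial_\sigma=U_1(\tau_\sigma-1)+U_2(\tau_{\sqrt2\sigma}-1)$, where $U_1$ and $U_2$ commute with $A$. As $A$ is abelian, each of its elements induces the identity on homology.
\end{proof}

\begin{lem}\label{lem:vanish}
We have $H_*(K(L);\cS(L))=0$.
\end{lem}

\begin{proof}
Write $\cS=\cS(L)$ and $\mathcal H_p=H_p(A;\cS)$. The Poincar\'e lemma for Schwartz forms along the fibres gives an exact sequence of $A$-modules
\[
0\longrightarrow\Lambda^2_\cO A\otimes_\cO\cS\longrightarrow A\otimes_\cO\cS\longrightarrow\cS\longrightarrow\cO\longrightarrow0 .
\]
Here $\sigma\otimes f\mapsto\partial_\sigma f$, and the map to $\cO$ is integration over the fibres. (Locally over $M$, its Fourier transform is the Koszul complex of the two fibre coordinates.) The sequence is $D$-equivariant if $D$ acts on $\Lambda^j_\cO A$ by $2^j$ and on the last term by $4$.

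Since $A$ is flat over $\cO$, we get a $D$-equivariant spectral sequence
\[
E^1_{j,p}=\Lambda^j_\cO A\otimes_\cO\mathcal H_p\ \Longrightarrow\ H_{j+p}(A;\cO)=\Lambda_\Q^{j+p}A\otimes_\Q\cO,\qquad 0\le j\le2 .
\]
By Lemma \ref{lem:deriv} the differential $E^1_{1,p}\to E^1_{0,p}$ is zero. Thus the quotient of $\mathcal H_p$ by the image of a subspace of $\Lambda^2_\cO A\otimes_\cO\mathcal H_{p-1}$ embeds in $H_p(A;\cO)$, on which $D$ acts by $2^{p+2}$. By induction on $p$, the space $\mathcal H_p$ is annihilated by a finite product of operators $D-2^m$ with $m\ge2$.

In particular $D-1$ is invertible on every $\mathcal H_p$, so $H_*(A\rtimes\langle D\rangle;\cS)=0$. This subgroup is normal in $K(L)$, and the Hochschild--Serre spectral sequence finishes the proof.
\end{proof}

\subsection{Bounding a product cycle}\label{sub:product}

The bundle $M'$ is the union of two charts, the total spaces of $L$ and $L^{-1}$. Put $K_\pm=K(L^{\pm1})$ and $\cS_\pm=\cS(L^{\pm1})$. Both groups act on $M'$ by maps which are M\"obius transformations on the fibres, and the two actions agree on $G$. So the amalgam
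\[
W=K_+*_GK_-
\]
acts on $M'$. It retracts onto $G$, compatibly with the projection $M'\to M$. Let $C=C^\infty(M',\R)$. Extension by zero makes $\cS_\pm$ a $K_\pm$-submodule of $C$.

A $G$-invariant function $f\in C$ commutes with $G$ inside $C\rtimes W$. For $\gamma\in H_p(G;\Q)$ we may therefore form the product
\[
\gamma\times[f]\in H_{p+1}(C\rtimes W;\Q),
\]
which is additive in $f$. For instance, $[g]\times[f]$ is represented in the bar resolution by $[g|f]-[f|g]$.

\begin{thm}\label{thm:boundary}
Let $\mathbf 1\in C$ be the constant function with value $1$. Then $\gamma\times[\mathbf 1]=0$ for every $\gamma\in H_*(G;\Q)$.
\end{thm}

\begin{proof}
Using a cut-off function of the norm on $L$, write $\mathbf 1=\rho_++\rho_-$ with $\rho_\pm\in\cS_\pm$ invariant under $G$. It suffices to show that $\gamma\times[\rho_\pm]$ vanishes in $H_*(\cS_\pm\rtimes K_\pm;\Q)$.

Multiplication by $2$ on $\cS_\pm$ induces an automorphism $\mu$ of this homology. It acts by $2^j$ on the term $H_*(K_\pm;\Lambda^j_\Q\cS_\pm)$ of the Hochschild--Serre spectral sequence. The terms with $j=1$ vanish by Lemma \ref{lem:vanish}, so $\mu-2$ is invertible. But $\mu(\gamma\times[\rho_\pm])=\gamma\times[2\rho_\pm]=2\,\gamma\times[\rho_\pm]$.
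\end{proof}

\subsection{A new line bundle}\label{sub:newbundle}

\begin{df}\label{df:ext}
Let $G'=(C/\Z)\rtimes W$, acting on $M'$ through $W$. Let $\Lambda=M'\times\C$ be the equivariant Hermitian line bundle on which $W$ acts through the first factor and $f\in C/\Z$ acts by $(p,z)\mapsto(p,\e(f(p))z)$. We call $(M',W,G',\Lambda)$ the \emph{extension} of $(M,G,L)$.
\end{df}

The central extension $\widetilde G=C\rtimes W$ of $G'$ by $\Z$ acts on the cover $M'\times\R$ of the unit circle bundle of $\Lambda$. Hence the Borel construction of that circle bundle is, up to fibre homotopy equivalence, the pull-back of $B\widetilde G\to BG'$. So the equivariant Chern class of $\Lambda$ is pulled back from the Euler class $x\in H^2(G')$ of this fibration.

\begin{prop}\label{prop:detect}
Let $\alpha_0,\alpha_1,\dots,\alpha_N\in H^*(W)$ and suppose that $\sum_k\alpha_kx^k=0$ in $H^*(G')$. Then $\alpha_1$ restricts to zero in $H^*(G)$.
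\end{prop}

\begin{proof}
Multiplication by a positive integer $m$ on $C/\Z$ defines an endomorphism of $G'$ which fixes the $\alpha_k$ and sends $x$ to $mx$. Varying $m$ gives $\alpha_1x=0$. By the Gysin sequence, $\alpha_1$ is the fibre integral of a class $\beta\in H^*(\widetilde G)$. Over $G$ the central extension is the product $G\times\Z$. So for $\gamma\in H_*(G;\Q)$ we have
\[
\langle\alpha_1,\gamma\rangle=\pm\langle\beta,\gamma\times[\mathbf 1]\rangle=0
\]
by Theorem \ref{thm:boundary}.
\end{proof}

\section{Constructing the foliations}\label{sec:construct}

Fix integers $n,r\ge1$ and put $q=n+2r$. Transversely, our foliations are towers of $r$ surface bundles over $\R^n$. We describe the base in \S\ref{sub:base}, the first $r-1$ floors in \S\ref{sub:tower} and the top floor in \S\ref{sub:top}.

\subsection{The base}\label{sub:base}

Let $M_0=\R^n$ and $\Lambda_0=\R^n\times\C$. Let $G_0$ be the group of the bundle maps
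\[
(p,z)\longmapsto\big(gp+v,\ \e(w\cdot p+c)\,z\big),\qquad g\in SL_n(\Q),\quad v,w\in\Q^n,\quad c\in\Q/\Z .
\]
As $M_0$ is contractible, the equivariant Chern class of $\Lambda_0$ is an element $x_0\in H^2(G_0)$.

\begin{lem}\label{lem:base}
The map $H^*(SL_n(\Q))\to H^{*+2n}(G_0)$ given by $b\mapsto b\,x_0^n$ is injective.
\end{lem}

\begin{proof}
The kernel $\mathcal N$ of $G_0\to SL_n(\Q)$ is an extension of $\Q^{2n}$ by the torsion group $\Q/\Z$. Its real cohomology therefore restricts isomorphically to that of the subgroup $\Z^{2n}$ on which $v,w$ are integral and $c=0$. The Borel construction of this subgroup acting on $M_0$ is a torus $T^{2n}$, on which $\Lambda_0$ becomes the Poincar\'e bundle. Its Chern class is $\pm\sum_k dv_k\wedge dw_k$, so $x_0^n$ generates the top group $H^{2n}(\mathcal N)\cong\R$. The edge map of the Hochschild--Serre spectral sequence to its top row thus sends $b\,x_0^n$ to a fixed non-zero multiple of $b$.
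\end{proof}

\subsection{The tower}\label{sub:tower}

Choose integers $a_1,\dots,a_{r-1}$ and $m_1,\dots,m_r$, and put $L_1=\Lambda_0^{m_1}$. For $j=1,\dots,r-1$ we make the following definitions inductively.
\begin{enumerate}
\item $(M_j,W_j,G_j,\Lambda_j)$ is the extension of $(M_{j-1},G_{j-1},L_j)$, and $x_j\in H^2(G_j)$ is its class from \S\ref{sub:newbundle}.
\item $T_j$ is the vertical tangent bundle of $M_j\to M_{j-1}$. It is a $W_j$-equivariant complex line bundle, and $y_j$ denotes its equivariant Chern class.
\item $L_{j+1}=\Lambda_j\otimes (T_j')^{a_j}\otimes\Lambda_0^{m_{j+1}}$, where $T'_j$ is the equivariant Hermitian line bundle associated with the circle bundle of rays in $T_j$.
\end{enumerate}
Here and below, bundles and classes are pulled back along $M_j\to M_{j-1}$ and $G_j\to W_j\to G_{j-1}$ without change of notation. The equivariant Chern classes $l_j$ of the $L_j$ are
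\begin{equation}\label{eq:l}
l_1=m_1x_0,\qquad l_{j+1}=x_j+a_jy_j+m_{j+1}x_0\quad(1\le j\le r-1).
\end{equation}

\subsection{The top floor}\label{sub:top}

Let $B$ be a closed connected oriented manifold with a homomorphism $\pi=\pi_1(B)\to G_{r-1}$, and let $\widetilde B$ be its universal cover. The manifold $Y=\widetilde B\times_\pi M_{r-1}$ has a foliation of codimension $q-2$, whose leaves are the images of the sets $\widetilde B\times\{p\}$. Equivariant bundles on $M_{r-1}$ give foliated bundles on $Y$. In particular the tangent bundle of $M_0$ gives a flat bundle $V$ with holonomy in $SL_n(\Q)$.

Let $\Sigma\to M_{r-1}$ be the unit sphere bundle of $L_r\oplus\C$. The circle action $t\cdot(u,v)=(tu,t^2v)$ on $\Sigma$ is locally free and commutes with $G_{r-1}$. Its orbits form a foliation of $\Sigma$ of codimension $q$. For $N\ge1$ we pull this foliation back to $\widetilde B\times\Sigma\times S^{2N+1}$ and pass to the manifold
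\[
E=\big((\widetilde B\times_\pi\Sigma)\times S^{2N+1}\big)/S^1,
\]
where the circle acts diagonally, and on $S^{2N+1}$ by scalars.

\begin{df}
We call $E$, with the resulting foliation of codimension $q$, a \emph{model of type $(n,r)$}.
\end{df}

The normal bundle of a model has a filtration by foliated subbundles, with successive quotients
\begin{equation}\label{eq:filtration}
T_r,\ T_{r-1},\ \dots,\ T_1,\ V .
\end{equation}
Here $T_r$ comes from the vertical tangent bundle of $\Sigma$ modulo the orbit direction. Its fibre at $(u,v)$ is the quotient of the fibre of $L_r\oplus\C$ by the complex line through $(u,2v)$. So $T_r$ is also a foliated complex line bundle, and we write $y_r\in H^2(E)$ for its Chern class.

\section{Computing the characteristic classes}\label{sec:compute}

We first express the classes of a model in terms of the $b_i$ and the $y_j$ (\S\ref{sub:forms}). We then integrate down the tower to find which polynomials in these classes can vanish on all models (\S\ref{sub:down}), and deduce Theorem \ref{thm:main} (\S\ref{sub:proof}).

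\subsection{Reduction to the Karoubi--Hamida forms}\label{sub:forms}

For a polynomial $P$ in $c_2,c_4,\dots$, let $P(y)$ be obtained by replacing each $c_{2k}$ with the $k^{\rm th}$ elementary symmetric function of $y_1^2,\dots,y_r^2$.

\begin{lem}\label{lem:forms}
There are non-zero real constants $\kappa_i$ with the following property. Let $z=\sum_Ih_IP_I$ be a linear combination of admissible monomials, where each $P_I$ is homogeneous, and let $d$ be the least weight of a non-zero $P_I$. Then on every model $E$ we have
\begin{equation}\label{eq:formula}
\Delta(z)\,y_r^{q-1-d}=\sum_{\operatorname{weight}(P_I)=d}\kappa_I\,b_I\,P_I(y)\,y_r^{q-1-d}\quad\text{in }H^*(E),
\end{equation}
where $\kappa_I=\prod_{i\in I}\kappa_i$.
\end{lem}

\begin{proof}
Split the filtration (\ref{eq:filtration}) smoothly. Choose a metric $\nu$ on $V$, and on each $T_j$ a Hermitian metric and an adapted complex connection $\nabla^1_j$. Along the leaves, the direct sum of the $\nabla^1_j$ and the flat connection on $V$ differs from the partial connection of $Q$ by a strictly triangular matrix of $1$-forms. Extending these forms to $E$ gives a triangular adapted connection $\nabla^1$ on $Q$.

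Write $\nabla^1_j=\nabla_j^0+2\pi\alpha_j$, with $\nabla^0_j$ unitary and $\alpha_j$ a real $1$-form. Put $\theta=\nu^{-1}d\nu$, and let $\nabla^0$ be the direct sum of the $\nabla^0_j$ and the metric connection $d+\theta/2$ on $V$. Then $\widetilde\nabla$ is triangular, so $\sum_k c_k(\widetilde\nabla)$ is the product of the contributions of its diagonal blocks.

Let $\eta_j$ be the Chern form of $\nabla_j^0$, which represents $y_j$. Up to constant factors, $d\alpha_j$ and $\eta_j$ are the real and imaginary parts of the curvature of $\nabla^1_j$, so both lie in $F^1$. The blocks $T_j$ together contribute
\begin{equation}\label{eq:lines}
\prod_{j=1}^r\Big((1+t\,d\alpha_j+dt\wedge\alpha_j)^2+\eta_j^2\Big).
\end{equation}
In the component of (\ref{eq:lines}) of degree $2k$, the part without $dt$ lies in $F^k$ and the coefficient of $dt$ lies in $F^{k-1}$.

On $V$ the connection is $d+s\theta$ with $s=(1-t)/2$, and its curvature is $ds\wedge\theta+(s^2-s)\theta^2$. Since $\Tr\theta^{2k}=0$, the trace of the $k^{\rm th}$ power of this curvature is $k(s^2-s)^{k-1}ds\wedge\omega_k$. The product of two such traces vanishes, so Newton's identities give
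\begin{equation}\label{eq:flat}
c_k(d+s\theta)=(2\pi)^{-k}(s-s^2)^{k-1}\,ds\wedge\omega_k\qquad(k\ge1).
\end{equation}
The integral of (\ref{eq:flat}) over $t\in[0,1]$ is $\kappa_k\omega_k$, for a constant $\kappa_k\ne0$.

Now let $i\ge3$ be odd. We multiply the two contributions and integrate over $t$. As $\omega_{i-1}=0$, the form assigned to $h_i$ is congruent to $\kappa_i\omega_i$ modulo $F^2$.

Finally, multiply the form assigned to $z$ by $\eta_r^{q-1-d}$. All the $P_I$ have even weight. Those of weight greater than $d$ therefore give terms in $F^{q+1}$, which vanish by (\ref{eq:bott}). In the other terms, for the same reason, we may replace each $h_i$ by $\kappa_i\omega_i$. What remains is a sum of products of closed forms, and its class is the right-hand side of (\ref{eq:formula}).
\end{proof}

\subsection{Integrating down the tower}\label{sub:down}

Let
\[
\Psi=\sum_{\mathbf k}\lambda_{\mathbf k}\,y_1^{k_1}\cdots y_r^{k_r},\qquad\lambda_{\mathbf k}\in H^*(SL_n(\Q)),
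\]
where $\mathbf k$ runs over the vectors of non-negative integers with sum $q-1$ and with $k_1,\dots,k_{r-1}$ even. Assume that $\Psi$ vanishes in the cohomology of every model of type $(n,r)$. Our aim is to deduce that most of the $\lambda_{\mathbf k}$ are zero.

We shall twice use the following identity in $\Z[l,\xi]/(\xi(\xi+l))$, valid for integers $w,k\ge1$:
\begin{equation}\label{eq:power}
\big(l+(1+w)\xi\big)^k=l^k+\big(1-(-w)^k\big)\,l^{k-1}\xi .
\end{equation}
It is checked by substituting $\xi=0$ and $\xi=-l$.

The bundle $M_j\to M_0$ has closed oriented fibres of dimension $2j$, and its base is contractible. We write $\int_j\colon H^*_{G_j}(M_j)\to H^{*-2j}(G_j)$ for integration over these fibres. We use the same symbol for the groups $W_j$ and $G_{j-1}$, as integration commutes with change of group.

\paragraph{Step 1} \textit{Remove the top floor}\smallskip

\noindent A model $E$ is the unit sphere bundle of $(L_r\otimes U)\oplus U^2$ over $Y\times\mathbb{CP}^N$, where $U$ is a line bundle whose Chern class $\xi$ generates $H^2(\mathbb{CP}^N)$. By the Gysin sequence, $H^*(E)$ agrees with $H^*(Y)[\xi]/(\xi(\xi+l_r))$ in degrees less than $2N$. The bundle $T_r$ is the quotient of $(L_r\otimes U)\oplus U^2$ by a trivial line bundle, so $y_r=l_r+3\xi$.

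Take $N$ large, apply (\ref{eq:power}) with $w=2$, and extract the coefficient of $\xi$ in $\Psi$. We find that
\[
\Phi_{r-1}=\sum_{\mathbf k}\big(1-(-2)^{k_r}\big)\,\lambda_{\mathbf k}\,y_1^{k_1}\cdots y_{r-1}^{k_{r-1}}\,l_r^{k_r-1}
\]
vanishes in $H^*(Y)$; terms with $k_r=0$ are omitted. Thus $\int_{r-1}\Phi_{r-1}$ pulls back to zero on every $B$. By Thom's theorem the rational homology of $G_{r-1}$ is spanned by such manifolds, and so $\int_{r-1}\Phi_{r-1}=0$ in $H^*(G_{r-1})$.

\paragraph{Step 2} \textit{Descend one floor}\smallskip

\noindent Let $j\ge1$. Suppose that $\Phi_j$ is a polynomial in $y_1,\dots,y_j,x_0,x_j$, with coefficients in $H^*(SL_n(\Q))$, such that $\int_j\Phi_j=0$ in $H^*(G_j)$. By (\ref{eq:l}) and Step 1 this is the case for $j=r-1$.

Write $\Phi_j=\sum_k\Phi_{j,k}\,x_j^k$. Each $\Phi_{j,k}$ comes from $H^*_{W_j}(M_j)$, and $\sum_k(\int_j\Phi_{j,k})\,x_j^k=0$. By Proposition \ref{prop:detect}, $\int_j\Phi_{j,1}$ restricts to zero on $G_{j-1}$.

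For the group $G_{j-1}$, the manifold $M_j$ is the projectivization of the equivariant bundle $L_j\oplus\C$. Its hyperplane class $\xi$ satisfies $\xi(\xi+l_j)=0$ and $y_j=l_j+2\xi$. By (\ref{eq:power}) with $w=1$, integration along $M_j\to M_{j-1}$ is given by
\begin{equation}\label{eq:rule}
y_j^k\longmapsto\begin{cases}2\,l_j^{k-1}&k\text{ odd},\\0&k\text{ even}.\end{cases}
\end{equation}
Define $\Phi_{j-1}$ by applying (\ref{eq:rule}) to $\Phi_{j,1}$ and then substituting (\ref{eq:l}). It is a polynomial in $y_1,\dots,y_{j-1},x_0,x_{j-1}$, and $\int_{j-1}\Phi_{j-1}=0$ in $H^*(G_{j-1})$.

\paragraph{Step 3} \textit{Reach the base}\smallskip

\noindent Step 1 lowers the polynomial degree by one, and each of the $r-1$ applications of Step 2 lowers it by two. The final degree is $q-2r=n$, so
\[
\Phi_0=\Big(\sum_{\mathbf k}R_{\mathbf k}(a,m)\,\lambda_{\mathbf k}\Big)\,x_0^n=0\quad\text{in }H^*(G_0),
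\]
where the $R_{\mathbf k}$ are integer polynomials in the parameters $a_j,m_j$. Lemma \ref{lem:base} gives
\begin{equation}\label{eq:R}
\sum_{\mathbf k}R_{\mathbf k}(a,m)\,\lambda_{\mathbf k}=0 .
\end{equation}
This holds for all integer values of the parameters, and hence as an identity of polynomials.

\paragraph{Step 4} \textit{Separate the monomials}\smallskip

\noindent If $r=1$ there is only one vector $\mathbf k$, and $R_{\mathbf k}=(1-(-2)^{q-1})m_1^n$ is non-zero. For $r\ge2$ we compute the coefficient of $a_1a_2\cdots a_{r-1}$ in $R_{\mathbf k}$. The parameter $a_j$ enters only through $l_{j+1}$, and the coefficient of $a_jx_j$ in $l_{j+1}^k$ is
\[
k(k-1)\,y_j\,(m_{j+1}x_0)^{k-2}.
\]
We apply this first with $j=r-1$ and $k=k_r-1$. The factor $y_{r-1}$ raises the exponent of $y_{r-1}$ to the odd number $k_{r-1}+1$, and (\ref{eq:rule}) turns that power into $2\,l_{r-1}^{k_{r-1}}$. Continuing downwards, we find that the coefficient is
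\[
2^{r-1}\big(1-(-2)^{k_r}\big)(k_r-1)(k_r-2)\;m_1^{k_1}\,m_r^{k_r-3}\prod_{1<j<r}k_j(k_j-1)\,m_j^{k_j-2}
\]
if $k_r\ge3$ and $k_j\ge2$ for $1<j<r$, and is zero otherwise. For distinct $\mathbf k$ satisfying these inequalities we obtain non-zero multiples of distinct monomials in the $m_j$. So (\ref{eq:R}) forces the corresponding $\lambda_{\mathbf k}$ to vanish.

\medskip
The four steps establish the following.

\begin{thm}\label{thm:descent}
Let $\Psi$ be as above and suppose that it vanishes on every model of type $(n,r)$. Then $\lambda_{\mathbf k}=0$ whenever $k_1,\dots,k_{r-1}\ge2$ and $k_r\ge3$.
\end{thm}

\begin{remark}
With equal weights in the circle action of \S\ref{sub:top}, the factor $1-(-2)^{k_r}$ would become $1-(-1)^{k_r}$. We would then lose the Pontryagin polynomials of weight $q-1$.
\end{remark}

\subsection{Independence of the admissible classes}\label{sub:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
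Suppose that $z=\sum_Ih_IP_I$ is a non-zero linear combination of admissible monomials, all of the same degree, with $\Delta(z)=0$. That degree is clearly positive. Each $P_I$ is homogeneous. Let $d$ be the least weight of a non-zero $P_I$, and choose $I_0$ for which it is attained. The only admissible monomial with $J=\emptyset$ is $1$, so $2\le d\le q-1$.

Let $2r$ be the least value of $\max J$ among the monomials $c_J$ occurring in $P_{I_0}$, and put $n=q-2r$. Then $n\ge1$, and $\max I_0\le n$ by admissibility. In passing to $P_{I_0}(y)$, the monomials with $\max J>2r$ become zero. The others remain linearly independent and become divisible by $y_1^2\cdots y_r^2$. Hence the symmetric polynomial $P_{I_0}(y)$ contains a monomial $y_1^{k_1}\cdots y_r^{k_r}$ with even exponents $2\le k_1\le\dots\le k_r$. Let $\mu_I$ be the coefficient of this monomial in $P_I(y)$, so that $\mu_{I_0}\ne0$.

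Assume first that $k_r+q-1-d\ge3$. By Lemma \ref{lem:forms}, the right-hand side of (\ref{eq:formula}) vanishes on every model of type $(n,r)$. Theorem \ref{thm:descent} then gives
\[
\sum_{\operatorname{weight}(P_I)=d}\kappa_I\,\mu_I\,b_I=0\quad\text{in }H^*(SL_n(\Q)).
\]
The $b_I$ with $\max I>n$ are zero. The others, which include $b_{I_0}$, are independent by Theorem \ref{thm:BY}. This contradicts $\mu_{I_0}\neq0$.

In the remaining case all the $k_j$ equal $2$ and $d=2r=q-1$. Then $n=1$, so $I_0=\emptyset$ and $z$ has degree $2d$. By the minimality of $d$ and $r$, it follows that $z$ is a non-zero multiple of $c_{2r}$. Here the classical argument applies. The homotopy fibre of $B\Gamma_2\to BO(2)$ is $3$-connected \cite{Th}, so the Hopf bundle over $\mathbb{CP}^2$ is the normal bundle of a Haefliger structure. The product of $r$ copies, together with a trivial structure of codimension one, defines a map $(\mathbb{CP}^2)^r\to B\Gamma_q$ under which $\Delta(c_{2r})=p_r$ pulls back to a generator of the top cohomology. This is again a contradiction.
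\end{proof}

\appendix
\section{A closed analytic example}\label{app}

The groups of Section \ref{sec:boundary} are large, but they are not needed to exhibit a single non-zero rigid class. We give an example in codimension $q=n+2$, for $n$ even and sufficiently large.

Let $t_1,\dots,t_n$ be the unit complex coordinates on $T^n$. The matrices $\operatorname{diag}(t_1^{w_1}\cdots t_n^{w_n},1)$, $w\in\Z^n$, act on $T^n\times\mathbb{CP}^1$. Together with the linear action on $T^n$, they define a real analytic, volume preserving action of $\Pi=\Z^n\rtimes SL_n(\Z)$.

For large $n$ the class $b_5\in H^9(SL_n(\Z))$ is non-zero \cite{Borel}. Choose a closed oriented $9$-manifold $B$ and a homomorphism $\pi_1(B)\to SL_n(\Z)$ with $\langle b_5,[B]\rangle\ne0$. The action on the normal subgroup $\Z^n\subset\Pi$ gives a flat torus bundle $B'\to B$ with a homomorphism $\pi_1(B')\to\Pi$. Then
\[
E=\widetilde{B'}\times_{\pi_1(B')}(T^n\times\mathbb{CP}^1)
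\]
is a closed manifold with a real analytic foliation of codimension $n+2$.

A pole of $\mathbb{CP}^1$ determines a submanifold $Y\subset E$ which is a union of leaves. It is a $T^{2n}$-bundle over $B$, and on its fibres the tangent bundle along $\mathbb{CP}^1$ restricts to the Poincar\'e bundle or its inverse. The leaves have codimension $n$ in $Y$, so $F^{n+1}$ restricts to zero there. The congruence $h_5\equiv\kappa_5\omega_5$ modulo $F^2$, from the proof of Lemma \ref{lem:forms}, therefore gives
\[
\big\langle\Delta(h_5c_2^{n/2}),[Y]\big\rangle=\pm\,n!\,\kappa_5\,\langle b_5,[B]\rangle\ne0 .
\]
This class is rigid, since $5+n>q+1$.

\begin{thebibliography}{99}

\bibitem{Baker} D.~Baker, \emph{On a class of foliations and the evaluation of their characteristic classes}, Comment. Math. Helv. \textbf{53} (1978).

\bibitem{Borel} A.~Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{7} (1974).

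\bibitem{BY} A.~Borel and J.~Yang, \emph{The rank conjecture for number fields}, Math. Res. Lett. \textbf{1} (1994).

\bibitem{Bott70} R.~Bott, \emph{On a topological obstruction to integrability}, Proc. Sympos. Pure Math. \textbf{16}, Amer. Math. Soc., 1970.

\bibitem{Bott72} R.~Bott, \emph{Lectures on characteristic classes and foliations}, in Lecture Notes in Math. \textbf{279}, Springer, 1972.

\bibitem{BH} R.~Bott and A.~Haefliger, \emph{On characteristic classes of $\Gamma$-foliations}, Bull. Amer. Math. Soc. \textbf{78} (1972).

\bibitem{CMSS} Z.~Choo, W.~Mannan, R.~J.~S\'anchez-Garc\'ia and V.~P.~Snaith, \emph{Computing Borel's regulator}, arXiv preprint, 2009.

\bibitem{Du} J.~L.~Dupont, \emph{Scissors congruences, group homology and characteristic classes}, World Scientific, 2001.

\bibitem{Go} C.~Godbillon, \emph{Cohomologies d'alg\`ebres de Lie de champs de vecteurs formels}, S\'eminaire Bourbaki 1972/73, expos\'e 421.

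\bibitem{Ha} N.~Hamida, \emph{Description explicite du r\'egulateur de Borel}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{330} (2000).

\bibitem{He73} J.~L.~Heitsch, \emph{Deformations of secondary characteristic classes}, Topology \textbf{12} (1973).

\bibitem{He78} J.~L.~Heitsch, \emph{Independent variation of secondary classes}, Ann. of Math. (2) \textbf{108} (1978).

\bibitem{Her} M.~R.~Herman, \emph{Simplicit\'e du groupe des diff\'eomorphismes de classe $C^\infty$, isotopes \`a l'identit\'e, du tore de dimension $n$}, C. R. Acad. Sci. Paris S\'er. A \textbf{273} (1971).

\bibitem{Hu81} S.~Hurder, \emph{On the secondary classes of foliations with trivial normal bundles}, Comment. Math. Helv. \textbf{56} (1981).

\bibitem{Hu09} S.~Hurder, \emph{Classifying foliations}, in Contemp. Math. \textbf{498}, Amer. Math. Soc., 2009.

\bibitem{Hu24} S.~Hurder, \emph{Rigid secondary characteristic classes}, preprint, 2024.

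\bibitem{KT} F.~W.~Kamber and Ph.~Tondeur, \emph{Foliated bundles and characteristic classes}, Lecture Notes in Math. \textbf{493}, Springer, 1975.

\bibitem{Mo} S.~Morita, \emph{A remark on the continuous variation of secondary characteristic classes for foliations}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{29} (1982).

\bibitem{Th} W.~Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. \textbf{80} (1974).

\end{thebibliography}

\end{document}
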